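\documentclass{amsart}
\usepackage{amssymb}

\title{Sharp Strichartz estimates on the Schwarzschild space-time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{\tilde p}
\newcommand{\tq}{\tilde q}
\newcommand{\ts}{\tilde s}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\begin{abstract}
By gluing model estimates with a local energy estimate, we prove that waves on the Schwarzschild space-time obey global-in-time Strichartz estimates, with no loss of derivatives, for all sharp admissible exponents. Earlier results covered only the nonsharp exponents, because local energy decay loses a logarithm at the photon sphere. Our estimate near the photon sphere holds in every spatial dimension $n\ge3$, for any static spherically symmetric metric whose photon sphere is nondegenerate.
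\end{abstract}

\maketitle

\section{Introduction}

We consider the wave equation
\begin{equation}\label{eq:wave}
\left\{
\begin{aligned}
\Box_g u&=\vartheta F,\\
(u,\pa_tu)|_{t=0}&=(u_0,u_1)
\end{aligned}
\right.
\end{equation}
on the Schwarzschild black hole of mass $M$, with $\vartheta$ a cutoff specified below. Marzuola, Metcalfe, Tataru and Tohaneanu \cite{MMTT} proved global Strichartz estimates for this equation when the exponents lie strictly inside the admissible range. The exponents on the boundary of that range, called \emph{sharp}, include the original $L^4$ estimate of Strichartz. They were left out of \cite{MMTT}, and to our knowledge they have remained open. We prove all of them.

The strategy is the one Baskin, Marzuola and Wunsch \cite{BMW} used outside polygons: cut the solution into pieces, treat each piece by a model Strichartz estimate, and control the commutators with a local smoothing estimate. Trapping prevents a direct application. We therefore use a cutoff at the photon sphere that depends on the energy and the angular momentum, and we prove a separate Strichartz estimate for the explicit wave that this cutoff leaves behind.

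We first describe the geometry. In $r>2M$ the metric is
\[
g=-(1-2M/r)\,dt^2+(1-2M/r)^{-1}dr^2+r^2d\omega^2 .
\]
As in \cite{MMTT}, we add to $t$ a function of $r$ that vanishes for $r\ge 5M/2$, so that $g$ extends smoothly across the future event horizon and the level sets of $t$ are spacelike. Fix $0<r_e<2M$ and pose \eqref{eq:wave} in $\{t\ge0,\ r>r_e\}$. The surface $r=r_e$ is spacelike, so no boundary condition is needed there. We write $z=r\omega\in\RR^3$ and $\nabla=(\pa_t,\nabla_z)$. The function $\vartheta\in C^\infty(\RR^3)$ is supported in $r>r_e$ and equals $1$ for large $r$.

The trapped null geodesics lie on the photon sphere $r=3M$. Choose units with $27M^2=1$, and in the static region $r>2M$ define $x$ by $dx=(1-2M/r)^{-1}dr$, with $x=0$ at $r=3M$. In the static coordinates, $\Box_gu=F$ is equivalent to $P(ru)=-(r-2M)F$, where
\begin{equation}\label{eq:P}
P=\pa_t^2-\pa_x^2+V(x)\nu^2+V_1(x),\qquad
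\nu=\Bigl(-\Delta_{\sph^{n-1}}+\tfrac{(n-2)^2}{4}\Bigr)^{1/2},
\end{equation}
with $n=3$, $V=(1-2M/r)r^{-2}$ and $V_1=(2M/r-1/4)V$. For small $a\in(0,1/2]$,
\begin{equation}\label{eq:V}
V(0)=1,\quad V'(0)=0,\qquad V>0\ \text{ and }\ V''<0\ \text{ on }[-3a,3a].
\end{equation}

In spatial dimension $n\ge3$, we call $(s,p,q)$ \emph{sharp admissible} if
\begin{equation}\label{eq:adm}
2<p<\infty,\qquad \frac2p=(n-1)\Bigl(\frac12-\frac1q\Bigr),\qquad s=\frac{n+1}{(n-1)p}.
\end{equation}
Then $2<q<\infty$ and $0<s<1$. For $n=3$ the conditions read $1/p+1/q=1/2$ and $s=2/p$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(s,p,q)$ and $(\ts,\tp,\tq)$ be sharp admissible with $n=3$. Solutions of \eqref{eq:wave} with compactly supported data satisfy
\begin{multline*}
\|\nabla(\vartheta u)\|_{L^p([0,\infty);\dot W^{-s,q}(\RR^3))}\\
\le C\Bigl(\|(\nabla_zu_0,u_1)\|_{L^2(r>r_e)}+\|F\|_{L^{\tp'}([0,\infty);\dot W^{\ts,\tq'}(\RR^3))}\Bigr),
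\end{multline*}
with $C$ independent of the data, their supports, and $F$.
\end{theorem}

\begin{remark}
The nonsharp estimates with $p,\tp<\infty$ follow by Sobolev embedding. Knapp's example rules out $1/p+1/q>1/2$, and the endpoint $(p,q)=(2,\infty)$ is false in Minkowski space. So the black hole costs nothing in either exponents or regularity.
\end{remark}

The new part of the proof is local in space. Fix an even $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$, and put $Y=(-3a,3a)\times\sph^{n-1}$ with the product metric. Define
\begin{align*}
\|v\|_{S}&=\|v\|_{L^p_tW^{1-s,q}}+\|\pa_tv\|_{L^p_tW^{-s,q}},\\
\|v\|_{LE}^2&=\int_{\RR\times Y}\bigl(|\pa_xv|^2+|v|^2+x^2|\pa_tv|^2+x^2|\nu v|^2\bigr).
\end{align*}
The first norm is used only for functions supported in a fixed compact spatial set, and is computed in coordinate charts.

\begin{theorem}\label{thm:photon}
Let $n\ge3$, and let $P$ have the form \eqref{eq:P}, where $V$ and $V_1$ are any smooth real functions on $[-3a,3a]$ and $V$ satisfies \eqref{eq:V}. If $Pv=0$ on $\RR\times Y$, then for every sharp admissible triple
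\[
\|\chi(x/a)v\|_S\le C\|v\|_{LE}.
\]
\end{theorem}

\section{The Model Strichartz Estimates}

We quote three known results. The first concerns bounded time intervals. Let $\cL$ be a second order operator on $\RR\times X$, $\dim X=n$, with smooth coefficients independent of $t$. Assume that its principal part is that of the wave operator of a Lorentzian metric for which the level sets of $t$ are spacelike.

\begin{theorem}[Local estimates; \cite{Kap,MSS,Tat}]\label{thm:local}
Let $I=[0,T]$, let $\phi$ be supported in a fixed compact subset of $X$, and let $\cL\phi=F_1+F_2$. For sharp admissible triples, with all time norms taken over $I$,
\[
\|\phi\|_{S}+\|(\phi,\nabla\phi)\|_{L^\infty L^2}
\lesssim\|(\phi,\nabla\phi)(0)\|_{L^2}+\|F_1\|_{L^1L^2}+\|F_2\|_{L^{\tp'}W^{\ts,\tq'}} .
\]
\end{theorem}

The second concerns the region near infinity. Let $\tilde g$ be the metric on $\RR^{1+3}$ obtained from the static form of $g$ by replacing $M$ with $M(1-\chi(2r/R))$. It equals $g$ for $r\ge R$, and for large $R$ it is a small long range perturbation of the Minkowski metric.

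\begin{theorem}[Estimates near infinity; Metcalfe--Tataru \cite{MT}]\label{thm:far}
Fix a sufficiently large $R$ and a ball $B\subset\RR^3$. Let $\Box_{\tilde g}\phi=F_1+F_2$ for $t\ge0$, with $F_1$ supported in $B$. For sharp admissible triples,
\[
\|\nabla\phi\|_{L^p\dot W^{-s,q}}+\|(\phi,\nabla\phi)\|_{L^2L^2(B)}
\lesssim\|\nabla\phi(0)\|_{L^2}+\|F_1\|_{L^2L^2}+\|F_2\|_{L^{\tp'}\dot W^{\ts,\tq'}} .
\]
\end{theorem}

The third collects standard facts about the sphere; see \cite{Sogge,BGT}. Fix $\beta\in C_c^\infty((0,\infty))$ equal to $1$ on $[1/2,4]$, and let $\lambda\ge1$. For $1<q<\infty$ and $0\le\mu\le1$, Bernstein's inequalities and interpolation give
\begin{equation}\label{eq:bern}
\begin{gathered}
\|\beta(\nu/\lambda)\|_{W^{\mu,q}\to L^q}+\|\beta(\nu/\lambda)\|_{L^q\to W^{-\mu,q}}\lesssim\lambda^{-\mu},\\
\|\nabla_\omega\beta(\nu/\lambda)\|_{L^q\to L^q}\lesssim\lambda ,
\end{gathered}
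\end{equation}
both on $\sph^{n-1}$ and for functions on $Y$. For $|\sigma|\le\pi/2$, the short time parametrix for the wave equation gives the kernel bound
\begin{equation}\label{eq:spherekernel}
\bigl|e^{i\sigma\nu}\beta(\nu/\lambda)(\omega,\omega')\bigr|
\lesssim\frac{\lambda^{n-1}}{(1+\lambda|\sigma|)^{(n-2)/2}\,\bigl(1+\lambda\bigl||\sigma|-d(\omega,\omega')\bigr|\bigr)^{2}} .
\end{equation}
Since $\nu=k+(n-2)/2$ on spherical harmonics of degree $k$, the operator $e^{i\pi\nu}$ is a unimodular constant times the antipodal map.

The gluing mechanism is contained in the next lemma.

\begin{lemma}\label{lem:glue}
Let $\phi$ be supported in a fixed compact subset of $X$. Then
\[
\|\phi\|_S\lesssim\|\phi\|_{H^1(\RR\times X)}+\|\cL\phi\|_{L^2(\RR\times X)} .
\]
The same holds on $[0,\infty)\times X$ if $\|(\phi,\nabla\phi)(0)\|_{L^2}$ is added on the right.
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty((-1,1))$ with $\sum_j\eta(t-j)=1$. The function $\eta(t-j)\phi$ has zero data at $t=j-1$. By Theorem~\ref{thm:local}, its $S$ norm is bounded by the $L^2$ norms of $\phi$, $\nabla\phi$ and $\cL\phi$ over $|t-j|<1$. These bounds are square summable in $j$, and $p\ge2$. On the half-line the term $j=0$ also involves the data.
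\end{proof}

\begin{remark}
Passing from local to global Strichartz estimates through local energy decay or local smoothing goes back to Smith--Sogge \cite{SS} and Staffilani--Tataru \cite{ST}; \cite{BMW} carries this out with several different models. On Schwarzschild, local energy estimates are due to Blue--Soffer \cite{BSo}, Blue--Sterbenz \cite{BSt}, Dafermos--Rodnianski \cite{DR} and \cite{MMTT}, among others. Some loss at the photon sphere is unavoidable \cite{Sb}. In \cite{MMTT} it is reduced to a logarithm, which the nonsharp exponents can absorb. Tohaneanu \cite{Toh} extended the nonsharp estimates to slowly rotating Kerr black holes.
\end{remark}

\begin{remark}
Burq, Guillarmou and Hassell \cite{BGH} discovered that Strichartz estimates can be lossless when local smoothing is not. They treated the Schr\"odinger equation with a hyperbolic trapped set under a pressure condition. See Lafontaine \cite{Laf} for waves outside two convex obstacles, and \cite{HSTZ,Zh} for recent work on surfaces with negatively curved trapped regions. The photon sphere is only normally hyperbolic \cite{WZ}. Its geodesics have conjugate points, so the dispersive estimate on logarithmic time intervals used in \cite{BGH} fails. We keep from \cite{BGH} the idea that instability produces extra dispersion, but we have it in just one direction.
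\end{remark}

\section{Local Energy Estimates and a Decomposition at the Photon Sphere}

We use two forms of the local energy estimate. In the static region, let $\cH$ be the energy space of $P$ on $\RR_x\times\sph^2$, with the conserved norm
\[
\|(v,\pa_tv)\|_\cH^2=\int\bigl(|\pa_tv|^2+|\pa_xv|^2+V|\nabla_\omega v|^2+2Mr^{-1}V|v|^2\bigr)\,dx\,d\omega .
\]

\begin{theorem}[Local energy decay on Schwarzschild]\label{thm:LE}\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite{BSt,DR,DRlect})} If $Pv=0$ on $\RR_t\times\RR_x\times\sph^2$, then $\|v\|_{LE}\lesssim\|(v,\pa_tv)(0)\|_\cH$.
\item[(b)] \textup{(\cite{MMTT})} Let $\Box_gu=G$ in $\{t\ge0,\ r>r_e\}$, with $G$ supported in a fixed compact spatial set disjoint from $r=3M$. For each $R_1$,
\[
\int_0^\infty\!\!\int_{r_e<r<R_1}\bigl(|\pa_ru|^2+|u|^2+(r-3M)^2|\nabla u|^2\bigr)\lesssim\|\nabla u(0)\|_{L^2}^2+\|G\|_{L^2L^2}^2 .
\]
\end{enumerate}
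\end{theorem}

The weight $x^2$ in the $LE$ norm prevents us from applying Lemma~\ref{lem:glue} to $\chi(x/a)v$. We now isolate the part of $v$ responsible for this. For the rest of this section and the next, $P$ is as in Theorem~\ref{thm:photon}. By \eqref{eq:V}, $1-V\simeq x^2$ and $-xV'\simeq x^2$.

Take the Fourier transform in $t$, with dual variable $E$, and expand in spherical harmonics. Then $\nu$ becomes a number, $P$ becomes $-\pa_x^2-\kappa^2+V_1$, and each coefficient of $v$ solves
\begin{equation}\label{eq:ode}
v''+\kappa^2v=V_1v,\qquad \kappa^2=E^2-V\nu^2=E^2-\nu^2+(1-V)\nu^2 .
\end{equation}
Its contribution to the $LE$ norm is
\[
\cN^2=\int_{-3a}^{3a}\bigl(|v'|^2+|v|^2+x^2(E^2+\nu^2)|v|^2\bigr)\,dx .
\]

Put $h=1/|E|$ and $\zeta=1-\nu^2/E^2$, so that $\kappa^2=E^2(1-V+V\zeta)$. Trapped rays correspond to $\zeta=0$. Fix $\varepsilon>0$ so small that, wherever $0<|x|\le3a$ and $|\zeta|\le32\varepsilon x^2$, we have $|\zeta|\le1/2$ and
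\begin{equation}\label{eq:kappa}
\kappa\simeq|E||x|,\qquad|\pa_x^j\pa_\nu^k\kappa|\lesssim|E||x|^{1-j}(|E|x^2)^{-k}.
\end{equation}
Here $\nu$ is regarded as a positive real variable. Define
\[
\psi(x,E,\nu)=\chi(x/a)\bigl(1-\chi(x/\sqrt h)\bigr)\chi\bigl(\zeta/(\varepsilon x^2)\bigr)
\]
for $|E|\ge a^{-2}$, and $\psi=0$ for $|E|<a^{-2}$. On $x>0$ we use the WKB solutions
\[
y_\pm=\kappa^{-1/2}e^{\pm i\Sigma},\qquad \Sigma(x,E,\nu)=\int_{2a}^x\kappa\,dx' ,
\]
and on $x<0$ the same formulas with base point $-2a$.

\begin{lemma}\label{lem:decomp}
Let $v$ solve \eqref{eq:ode}. Then $\chi(x/a)v=\phi+w$, where
\begin{equation}\label{eq:good}
\int\bigl(|\phi'|^2+(1+E^2+\nu^2)|\phi|^2+|P\phi|^2\bigr)\,dx\lesssim\cN^2,
\end{equation}
and on each of the half-lines $x>0$ and $x<0$
\[
w=\psi\,(g_+y_++g_-y_-),\qquad|g_\pm|^2\lesssim h\cN^2 .
\]
The numbers $g_\pm$ depend on the half-line and are linear in $v$. The implicit constants do not depend on $E$ or $\nu$.
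\end{lemma}

The analysis of \eqref{eq:ode} below is close to the one in \cite{MMTT}.

\begin{proof}
Suppose first that $|E|<a^{-2}$ or $|\zeta|>8\varepsilon a^2$. Then $\psi=0$, and we take $\phi=\chi(x/a)v$. Only the term $(E^2+\nu^2)|\phi|^2$ in \eqref{eq:good} needs an argument. Multiplying \eqref{eq:ode} by $\chi(x/a)^2\bar v$ and integrating gives
\[
|E^2-\nu^2|\int|\phi|^2\lesssim\cN^2 .
\]
This is enough, since here $E^2+\nu^2\lesssim1+|E^2-\nu^2|$.

In the remaining case $\nu\simeq|E|=1/h$. Set
\[
\ell=\max\bigl(h,|\zeta|/(2\varepsilon)\bigr)^{1/2}\le2a .
\]
Then $\psi=0$ for $|x|\le\ell$, $\psi=\chi(x/a)$ for $|x|\ge2\ell$, and $|\pa_x^j\psi|\lesssim|x|^{-j}$.

\emph{The outer region.} On $[\ell,3a]$ the bounds \eqref{eq:kappa} hold and $\kappa x\gtrsim1$. We have $y_\pm''+\kappa^2y_\pm=\Theta y_\pm$, where $\Theta=\kappa^{1/2}(\kappa^{-1/2})''=O(x^{-2})$. Define
\[
\alpha_\pm=\pm\frac1{2i}(v'y_\mp-vy_\mp') .
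\]
Then $v=\alpha_+y_++\alpha_-y_-$ and $v'=\alpha_+y_+'+\alpha_-y_-'$. Writing $\alpha=(\alpha_+,\alpha_-)$, we get $|\alpha|^2\simeq\kappa|v|^2+\kappa^{-1}|v'|^2$ and
\[
|\alpha_\pm'|=\tfrac12|(V_1-\Theta)\,y_\mp v|\lesssim hx^{-3}|\alpha| .
\]
Now $\int_\ell^{3a}hx^{-3}dx\le1$ and $\int_{2a}^{3a}|\alpha|^2\lesssim h\cN^2$. Gronwall's inequality gives $|\alpha|^2\lesssim h\cN^2$ on $[\ell,3a]$.

Put $g_\pm=\alpha_\pm(2a)$ and $e=v-g_+y_+-g_-y_-$. Then $|\alpha_\pm-g_\pm|\lesssim(h/x^2)h^{1/2}\cN$ and $Pe=(\Theta-V_1)(g_+y_++g_-y_-)$. The same argument applies on $x<0$. Thus, for $\ell\le|x|\le2a$,
\begin{align}
|E||v|+|x|^{-1}|v'|&\lesssim|x|^{-1/2}\cN,\label{eq:outer}\\
|E||e|+|x|^{-1}|e'|+|Pe|&\lesssim(h/x^2)|x|^{-1/2}\cN .\label{eq:error}
\end{align}

\emph{The inner region.} In this step all integrals are over $[-\ell,\ell]$. We use the identities
\begin{align}
(x|v|^2)'&=|v|^2+2x\Re(v\bar v'),\label{eq:id1}\\
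\bigl(\Re(v'\bar v)\bigr)'&=|v'|^2+(V_1-\kappa^2)|v|^2,\label{eq:id2}\\
\bigl(x|v'|^2+x\kappa^2|v|^2+\Re(v'\bar v)\bigr)'&=2|v'|^2-xV'\nu^2|v|^2+V_1(x|v|^2)' .\label{eq:id3}
\end{align}
The last is the positive commutator identity for the multiplier $x\pa_x+1/2$. By \eqref{eq:outer}, the quantities differentiated on the left are, at $x=\pm\ell$, of sizes $O(h^2\cN^2)$, $O(h\cN^2)$ and $O(\ell^2\cN^2)$ respectively.

By the definition of $\cN$, $\int|xvv'|\le h\cN^2$. Hence \eqref{eq:id1} gives $\int|v|^2\lesssim h\cN^2$, and the last term of \eqref{eq:id3} has integral $O(h\cN^2)$. Since $h\le\ell^2$, integrating \eqref{eq:id3} yields
\begin{equation}\label{eq:inner1}
\int\bigl(|v'|^2+E^2x^2|v|^2\bigr)\lesssim\ell^2\cN^2 .
\end{equation}
We claim that also
\begin{equation}\label{eq:inner2}
E^2\int|v|^2\lesssim\cN^2 .
\end{equation}
If $\ell^2=h$, then \eqref{eq:inner1} gives $\int|xvv'|\lesssim h^2\cN^2$, and \eqref{eq:inner2} follows from \eqref{eq:id1}. Otherwise $|E^2-\nu^2|=2\varepsilon\ell^2E^2$. Integrating \eqref{eq:id2} and using \eqref{eq:inner1} then gives $\ell^2E^2\int|v|^2\lesssim\ell^2\cN^2$, which is \eqref{eq:inner2}.

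\emph{Conclusion.} Write $\phi=\psi_0v+\psi e$ with $\psi_0=\chi(x/a)-\psi$. The function $\psi_0$ is supported in $|x|\le\min(2\ell,2a)$ and satisfies $|\pa_x^j\psi_0|\lesssim\ell^{-j}$. By \eqref{eq:outer}, the bounds \eqref{eq:inner1} and \eqref{eq:inner2} extend to this support. Therefore
\[
\|P(\psi_0v)\|_{L^2}=\|2\psi_0'v'+\psi_0''v\|_{L^2}\lesssim(1+h/\ell^2)\cN\lesssim\cN,
\]
and $\psi_0v$ satisfies \eqref{eq:good}. By \eqref{eq:error}, each of $E\psi e$, $(\psi e)'$ and $P(\psi e)$ is $O((h/x^2)|x|^{-1/2}\cN)$. Since
\[
\int_{|x|\ge\sqrt h}(h/x^2)^2\,|x|^{-1}dx\lesssim1,
\]
the function $\psi e$ satisfies \eqref{eq:good} as well.
\end{proof}

\begin{remark}
For $\zeta=0$, the quantity $|y_\pm|^2$ is comparable to $h/|x|$. Each of the roughly $\log(1/h)$ dyadic shells between $\sqrt h$ and $a$ then contributes equally to $\int|w|^2$. This is the logarithmic loss in local energy decay, and Lemma~\ref{lem:decomp} confines it to $w$.
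\end{remark}

\section{Strichartz Estimates for the Incoming and Outgoing Waves}

We show that a wave of the form $w$ cannot be concentrated in two distant shells. Fix a dyadic $\lambda\ge a^{-2}/2$, and let $E$ range over $\lambda\le|E|<2\lambda$. For dyadic $\rho$, let $c_\rho(x,E,\nu)$ be measurable in $E$ and smooth in $(x,\nu)$. Assume that it is supported in $\{\rho/2\le x\le2\rho\}\cap\operatorname{supp}\psi$ and that
\begin{equation}\label{eq:symbol}
|\pa_x^j\pa_\nu^kc_\rho|\le C_{jk}\,\rho^{-j}(\lambda\rho^2)^{-k}.
\end{equation}
Only those $\rho$ with $\lambda\rho^2\gtrsim1$ and $\rho\le4a$ occur, and $\beta(\nu/\lambda)=1$ on the supports. For $f\in L^2(\RR_E\times\sph^{n-1})$ set
\[
T_\rho^E=\rho^{-1/2}c_\rho(x,E,\nu)e^{i\Sigma(x,E,\nu)},\qquad
T_\rho f=\int_{\lambda\le|E|<2\lambda}e^{-iEt}\,T^E_\rho f(E)\,dE .
\]
Thus $T_\rho^E$ maps functions on $\sph^{n-1}$ to functions on $Y$.

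\begin{proposition}\label{prop:model}
For every sharp admissible triple,
\[
\Bigl\|\sum_\rho T_\rho f\Bigr\|_{L^p(\RR;L^q(Y))}\lesssim\lambda^s\|f\|_{L^2},
\]
with a constant that depends on the amplitudes only through the $C_{jk}$.
\end{proposition}

The key is an estimate at fixed energy and at the Stein--Tomas exponent $q_c=2(n+1)/(n-1)$.

\begin{lemma}\label{lem:offdiag}
If $\rho\ge8\rho'$ and $L=\log(\rho/\rho')$, then uniformly in $E$,
\[
\|T_\rho^E(T_{\rho'}^E)^*\|_{L^{q_c'}(Y)\to L^{q_c}(Y)}\lesssim L\,(\rho'/\rho)^{1/(n+1)}\lambda^{2/q_c}.
\]
\end{lemma}

\begin{proof}
The operator $G=T_\rho^E(T_{\rho'}^E)^*$ has an integral kernel in $(x,x')$ whose values are functions of $\nu$, namely
\[
(\rho\rho')^{-1/2}\,c_\rho(x,E,\nu)\,\overline{c_{\rho'}(x',E,\nu)}\,e^{i\Phi},\qquad\Phi=\int_{x'}^x\kappa .
\]
Let $U(\sigma)$ be the operator in the variable $x$ alone with kernel
\begin{equation}\label{eq:U}
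U(\sigma;x,x')=(\rho\rho')^{-1/2}\int_0^\infty c_\rho(x,E,\nu)\,\overline{c_{\rho'}(x',E,\nu)}\,e^{i(\Phi-\sigma\nu)}\,d\nu .
\end{equation}
Fourier inversion in $\nu$ gives
\begin{equation}\label{eq:G}
G=\frac1{2\pi}\int_\RR U(\sigma)\otimes e^{i\sigma\nu}\beta(\nu/\lambda)\,d\sigma .
\end{equation}
With $m(\sigma)=(1+|\sigma|/L)^{-2}$, we claim that
\begin{equation}\label{eq:Ubounds}
\|U(\sigma)\|_{L^2\to L^2}\lesssim m(\sigma),\qquad
\|U(\sigma)\|_{L^1\to L^\infty}\lesssim\lambda^{1/2}(\rho'/\rho)^{1/2}m(\sigma).
\end{equation}

We first prove these without the factor $m$. We have $U(\sigma)=\cT_\rho e^{-i\sigma\nu}\cT_{\rho'}^*$, where
\[
\cT_\rho b(x)=\rho^{-1/2}\int c_\rho e^{i\Sigma}\,b(\nu)\,d\nu
\]
maps $L^2(d\nu)$ to $L^2(dx)$. Substitute $x=\rho X$ and $\nu=|E|+\lambda\rho^2N$. Then $(X,N)$ ranges over a bounded set, and the amplitude has bounded derivatives. Up to a function of $\nu$ alone, $\Sigma=\lambda\rho^2\Psi(X,N)$, where $\Psi$ has bounded derivatives by \eqref{eq:kappa} and
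\[
-\Psi_{XN}=\rho V\nu/\kappa\simeq1 .
\]
H\"ormander's $L^2$ estimate for nondegenerate oscillatory integrals \cite[Ch.~IX, \S1]{Stein} gives $\|\cT_\rho\|\lesssim1$. Hence $\|U(\sigma)\|_{L^2\to L^2}\lesssim1$.

Next put $W=\lambda\rho'^2\gtrsim1$. The amplitude in \eqref{eq:U} is supported in an interval of $\nu$ of length $O(W)$, and its $k$-th derivative is $O(W^{-k})$. Since $x\ge2x'$, \eqref{eq:kappa} gives
\[
|\pa_\nu\Phi|\lesssim L,\qquad
-\pa_\nu^2\Phi=\int_{x'}^x\frac{VE^2}{\kappa^3}\simeq\frac1W,\qquad
|\pa_\nu^k\Phi|\lesssim W^{1-k}\quad(k\ge2).
\]
By van der Corput's lemma,
\[
|U(\sigma;x,x')|\lesssim(\rho\rho')^{-1/2}W^{1/2}=\lambda^{1/2}(\rho'/\rho)^{1/2}.
\]
This proves \eqref{eq:Ubounds} for $|\sigma|\le C_0L$, for any fixed $C_0$. If $C_0$ is large and $|\sigma|>C_0L$, two integrations by parts give
\[
|U(\sigma;x,x')|\lesssim(\rho\rho')^{-1/2}W(W|\sigma|)^{-2}\lesssim(\rho\rho')^{-1/2}\sigma^{-2}.
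\]
The kernel is supported in $x\simeq\rho$, $x'\simeq\rho'$, and $W\gtrsim1$, so both bounds in \eqref{eq:Ubounds} follow in this range too.

The spherical factor in \eqref{eq:G} refocuses at $\sigma\in\pi\ZZ$. We decompose around these times, as in the proof of the Stein--Tomas theorem. For $j\in\ZZ$ and dyadic $\delta$ with $1/\lambda\le\delta\le2$, let $G_{j,\delta}$ be the part of \eqref{eq:G} where
\[
\delta/2<|\sigma-\pi j|\le\min(\delta,\pi/2).
\]
For $\delta=1/\lambda$ we drop the lower bound. The first estimate in \eqref{eq:Ubounds} gives
\[
\|G_{j,\delta}\|_{L^2\to L^2}\lesssim\delta\,m(\pi j).
\]
By \eqref{eq:spherekernel} and the formula for $e^{i\pi\nu}$, the absolute value of the kernel of $e^{i\sigma\nu}\beta(\nu/\lambda)$ has integral $O(\lambda^{n-2}(\lambda\delta)^{-(n-2)/2})$ over this set of $\sigma$, uniformly in $\omega$ and $\omega'$. With the second estimate in \eqref{eq:Ubounds}, this gives
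\[
\|G_{j,\delta}\|_{L^1\to L^\infty}\lesssim(\rho'/\rho)^{1/2}\lambda^{(n-1)/2}\delta^{-(n-2)/2}m(\pi j).
\]
Interpolate, with weight $2/(n+1)$ on the last bound:
\[
\|G_{j,\delta}\|_{L^{q_c'}\to L^{q_c}}\lesssim(\rho'/\rho)^{1/(n+1)}\lambda^{2/q_c}\,\delta^{1/(n+1)}m(\pi j).
\]
The sum over $\delta$ converges, and $\sum_jm(\pi j)\lesssim L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We first bound a single shell. At fixed $E$ and $\nu$,
\[
P(c_\rho e^{i\Sigma})=\bigl(-c_\rho''-2i\kappa c_\rho'-i\kappa'c_\rho+V_1c_\rho\bigr)e^{i\Sigma}=O(\lambda),
\]
by \eqref{eq:kappa}, \eqref{eq:symbol} and $\rho^{-2}\lesssim\lambda$. Plancherel's theorem then gives
\[
\|T_\rho f\|_{H^1(\RR\times Y)}+\|PT_\rho f\|_{L^2}\lesssim\lambda\|f\|_{L^2}.
\]
By Lemma~\ref{lem:glue}, $\|T_\rho f\|_{L^pW^{1-s,q}}\lesssim\lambda\|f\|_{L^2}$. By \eqref{eq:bern}, $\|T_\rho f\|_{L^pL^q}\lesssim\lambda^s\|f\|_{L^2}$. Thus for all $\rho,\rho'$ and all sharp admissible triples,
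\begin{equation}\label{eq:diag}
\|T_\rho T_{\rho'}^*\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim\lambda^{2s}.
\end{equation}

The triple $(1/2,q_c,q_c)$ is sharp admissible, and we improve \eqref{eq:diag} for it. Let $\rho\ge8\rho'$, write $q=q_c$, and let $B$ be the bound in Lemma~\ref{lem:offdiag}. The operator $T_\rho T_{\rho'}^*$ is a Fourier multiplier in $t$ with symbol a constant times $G(E)=T^E_\rho(T_{\rho'}^E)^*$. Below, $E$ is restricted to $\lambda\le|E|<2\lambda$. The inequalities of Hausdorff--Young, Minkowski and H\"older give
\begin{align*}
\|T_\rho T_{\rho'}^*F\|_{L^q(\RR\times Y)}
&\lesssim\|G\hat F\|_{L^q_YL^{q'}_E}\le\|G\hat F\|_{L^{q'}_EL^q_Y}
\lesssim B\|\hat F\|_{L^{q'}_YL^{q'}_E}\\
&\lesssim B\lambda^{1-2/q}\|\hat F\|_{L^{q'}_YL^q_E}
\lesssim B\lambda^{1-2/q}\|F\|_{L^{q'}(\RR\times Y)} .
\end{align*}
Here $B\lambda^{1-2/q}\simeq L(\rho'/\rho)^{1/(n+1)}\lambda$. Every other sharp admissible triple lies strictly between $(1/2,q_c,q_c)$ and a further sharp admissible triple. Interpolating with \eqref{eq:diag} and taking adjoints, we obtain $\theta=\theta(p)>0$ such that
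\[
\|T_\rho T_{\rho'}^*\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim\lambda^{2s}\min(\rho/\rho',\rho'/\rho)^\theta
\]
for all $\rho$ and $\rho'$.

Finally, let $F_\rho$ be the restriction of $F$ to $\rho/2\le x\le2\rho$, so that $T_\rho^*F=T_\rho^*F_\rho$. By Schur's test,
\[
\Bigl\|\sum_\rho T_\rho^*F\Bigr\|_{L^2}^2
=\sum_{\rho,\rho'}\langle T_\rho T_{\rho'}^*F_{\rho'},F_\rho\rangle
\lesssim\lambda^{2s}\sum_\rho\|F_\rho\|_{L^{p'}L^{q'}}^2 .
\]
The shells have bounded overlap and $p',q'\le2$, so the last sum is $O(\|F\|_{L^{p'}L^{q'}}^2)$. The proposition follows by duality.
\end{proof}

\section{Proofs of Theorems \ref{thm:photon} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:photon}]
We may assume $\|v\|_{LE}<\infty$, so that $v\in L^2(\RR\times Y)$. Apply Lemma~\ref{lem:decomp} to each spherical harmonic coefficient of $\hat v(E)$, and invert the Fourier transform. This gives $\chi(x/a)v=\phi+w$. By \eqref{eq:good}, Plancherel's theorem and Lemma~\ref{lem:glue},
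\[
\|\phi\|_S\lesssim\|\phi\|_{H^1}+\|P\phi\|_{L^2}\lesssim\|v\|_{LE}.
\]

The function $w$ is a sum of four terms. By reflection in $x$ and complex conjugation, it suffices to treat $\psi g_+y_+$ on $x>0$, which we again call $w$. Let $w_\lambda$ be its part with $\lambda\le|E|<2\lambda$. Let $A_\lambda^2$ be the sum of $\cN^2$ over all spherical harmonics, integrated over these energies. Then $\sum_\lambda A_\lambda^2\lesssim\|v\|_{LE}^2$.

Take $\gamma\in C_c^\infty((1/2,2))$ with $\sum_\rho\gamma(x/\rho)=1$ for $x>0$. Up to a constant factor, $w_\lambda=\sum_\rho T_\rho f$ with
\[
c_\rho=\gamma(x/\rho)\,\psi\,(\lambda\rho/\kappa)^{1/2},\qquad f=\lambda^{-1/2}g_+,\qquad\|f\|_{L^2}\lesssim\lambda^{-1}A_\lambda .
\]
These amplitudes satisfy \eqref{eq:symbol}. So do $\lambda^{-1}(\pa_xc_\rho+i\kappa c_\rho)$ and $\lambda^{-1}Ec_\rho$, which arise from $\lambda^{-1}\pa_xw_\lambda$ and $\lambda^{-1}\pa_tw_\lambda$. Proposition~\ref{prop:model} and \eqref{eq:bern} therefore give
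\begin{align*}
\lambda^{1-s}\|w_\lambda\|_{L^pL^q}+\lambda^{-s}\|w_\lambda\|_{L^pW^{1,q}}&\lesssim A_\lambda,\\
\lambda^{1-s}\|\pa_tw_\lambda\|_{L^pW^{-1,q}}+\lambda^{-s}\|\pa_tw_\lambda\|_{L^pL^q}&\lesssim A_\lambda .
\end{align*}
Since $q\ge2$ and $0<s<1$, real interpolation \cite{BL} gives
\[
(L^q,W^{1,q})_{1-s,2}=B^{1-s}_{q,2}\subset W^{1-s,q},\qquad
(W^{-1,q},L^q)_{1-s,2}=B^{-s}_{q,2}\subset W^{-s,q}.
\]
Apply the $J$-method to $\sum_\lambda w_\lambda(t)$ and $\sum_\lambda\pa_tw_\lambda(t)$ at each time, and then Minkowski's inequality with $p\ge2$. The result is $\|w\|_S^2\lesssim\sum_\lambda A_\lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the data and $F$ are smooth and compactly supported, and that the sum of norms on the right of the estimate equals $1$. Hardy's inequality bounds $u_0$ in $L^2$ on bounded sets. Multiplication by a smooth function that is constant for large $r$ is bounded on $\dot W^{1-s,q}$, $\dot W^{-s,q}$ and $\dot W^{\ts,\tq'}$. For functions supported in a fixed compact set, the $S$ norm controls $\|\nabla\cdot\|_{L^p\dot W^{-s,q}}$.

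Take $a$ so small that $|x|\le3a$ lies in $r>5M/2$, and take $R$ as in Theorem~\ref{thm:far}. Call $G$ an \emph{acceptable error} if $\|G\|_{L^2L^2}\lesssim1$ and $G$ is supported in a fixed compact subset of $\{r>r_e\}\setminus\{|x|<a/4\}$. Split
\[
\vartheta F=F_0+F_1+F_\infty,\qquad F_0=\chi(2x/a)\vartheta F,\qquad F_\infty=\bigl(1-\chi(r/2R)\bigr)\vartheta F .
\]
For each piece we construct a function that satisfies the desired estimate and solves the equation up to an acceptable error.

\emph{The photon sphere.} Let $\mathcal U(t)$ be the unitary group of $P$ on $\cH$. By Theorem~\ref{thm:LE}(a) and Theorem~\ref{thm:photon}, its solutions satisfy
\begin{equation}\label{eq:static}
\|\chi(x/a)v\|_S+\|v\|_{LE}\lesssim\|(v,\pa_tv)(0)\|_\cH
\end{equation}
for every sharp admissible triple. The dual of the bound on $\pa_tv$ is
\[
\Bigl\|\int\mathcal U(-t')\bigl(0,f(t')\bigr)\,dt'\Bigr\|_\cH\lesssim\|f\|_{L^{\tp'}W^{\ts,\tq'}}
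\]
for $f$ supported in $|x|\le a$. Compose this with \eqref{eq:static}. Since $\tp'<2<p$, the Christ--Kiselev lemma \cite{CK} lets us restrict the integral to $0<t'<t$.

Now let $v$ solve $Pv=-(r-2M)F_0$ for $t\ge0$ in the static region, with data $r\chi(2x/a)(u_0,u_1)$. We have shown that the left side of \eqref{eq:static}, taken over $t\ge0$, is $O(1)$. Put $u^0=\chi(x/a)v/r$. Then $\Box_gu^0-F_0$ is a commutator term supported in $a\le|x|\le2a$. It is controlled by $\|v\|_{LE}$, so it is an acceptable error.

\emph{The rest of the bounded region.} The source $F_1$ is supported in a compact subset of $\{r>r_e\}\setminus\{|x|<a/2\}$. Use a partition of unity in $t$ to split it into pieces $F_{1,j}$, $j\ge0$, supported in intervals of a small fixed length $\tau$. Solve forward in time for each piece, with zero data, and cut the solution off smoothly during the following interval of length $\tau$. Let $u^1$ be the sum of these functions.

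For small $\tau$, finite speed of propagation keeps $u^1$ in a fixed compact subset of $\{r>r_e\}\setminus\{|x|<a/4\}$. By Theorem~\ref{thm:local}, the $S$ norm of the $j$-th function and the $L^2$ norm of its cutoff error are both $O(\|F_{1,j}\|_{L^{\tp'}W^{\ts,\tq'}})$. These numbers lie in $\ell^{\tp'}\subset\ell^2\subset\ell^p$. So $\|u^1\|_S\lesssim1$, and $\Box_gu^1-F_1$ is an acceptable error.

\emph{The region near infinity.} Solve $\Box_{\tilde g}\phi=F_\infty$ with zero data, and put $u^\infty=(1-\chi(r/R))\phi$. By Theorem~\ref{thm:far}, $u^\infty$ satisfies the desired estimate and $\Box_gu^\infty-F_\infty$ is an acceptable error.

\emph{The remainder.} Let $u'=u-u^0-u^1-u^\infty$. Then $\Box_gu'$ is an acceptable error. The data of $u'$ have bounded energy and vanish for $|x|\le a/2$. Theorem~\ref{thm:LE}(b) therefore bounds the local energy of $u'$. Split $\vartheta u'$ into three parts by a smooth partition of unity in $r$.

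The first part is supported in $|x|\le a/12$. The function $ru'$, extended by zero to $t<0$, solves $P(ru')=0$ for all $t\in\RR$ and $|x|<a/4$, and its $LE$ norm there is $O(1)$. Theorem~\ref{thm:photon}, with $a/12$ in place of $a$, bounds this part.

The second part is compactly supported in $r>r_e$, away from the photon sphere. There the local energy norm does not degenerate, so Lemma~\ref{lem:glue} applies on the half-line.

The third part is supported in $r\ge R$. It solves the wave equation for $\tilde g$ with a spatially compactly supported source that is bounded in $L^2L^2$, so Theorem~\ref{thm:far} applies.
\end{proof}

\section{A short comment on other backgrounds}

Theorem~\ref{thm:photon} uses only \eqref{eq:P} and \eqref{eq:V}. For a metric $-f\,dt^2+f^{-1}dr^2+r^2d\omega^2$ in $1+n$ dimensions, the substitution $v=r^{(n-1)/2}u$ puts the wave operator in the form \eqref{eq:P} with $V=f/r^2$. After rescaling $t$ and $x$, the theorem therefore applies near any nondegenerate positive maximum of $f/r^2$. This covers the photon spheres of the Reissner--Nordstr\"om, Schwarzschild--de Sitter and Schwarzschild--Tangherlini black holes. On each of them, a degenerate local energy estimate near the photon sphere implies the sharp Strichartz estimates there. For $n\ge4$ we have not treated the endpoint $p=2$.

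Our argument does not cover rotating black holes. The radial equation on Kerr also separates, so one can expect an analogue of Lemma~\ref{lem:decomp}. The proof of Lemma~\ref{lem:offdiag}, however, uses the fact that all geodesics on the round sphere refocus at the same times, which is no longer true on Kerr. The factor $\delta^{1/(n+1)}$ in that proof leaves some room, and this suggests the following.

\begin{conjecture}
Theorem~\ref{thm:main} holds on every subextremal Kerr space-time.
\end{conjecture}

\end{document}
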